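# Orthonormal curvelet and shearlet bases exist exactly in odd dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide in every dimension $d\ge2$ whether $L^2(\mathbb R^d)$ has a well-localized basis of curvelets or shearlets. For odd $d$ we construct an orthonormal curvelet basis, and an orthonormal shearlet basis with finitely many Schwartz generators. They identify the associated coorbit spaces, including quasi-Banach ones, with sequence spaces. For even $d$ there is no Riesz basis of curvelet or shearlet molecules of high order, whatever their positions, scales and orientations. Real-valued bases exist exactly when $d\equiv1\pmod4$.

## 1. Introduction

Coorbit theory [9, 16] attaches function spaces to a continuous frame and discretizes them. Its general machinery produces redundant frames. To identify a coorbit space with a full sequence space, one supplies a well-localized basis from outside. Kempka, Schäfer and Ullrich [16] use Meyer wavelets for this, and for modulation spaces one uses Wilson bases. For curvelets and shearlets, to my knowledge, neither such a basis nor a proof of its impossibility was known in any dimension $d\ge2$.

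The best previous results are the following.

* Well-localized *frames* were constructed by Smith [20], Candès–Donoho [4] and Guo–Labate–Lim–Weiss–Wilson [12]. Banach frames for shearlet coorbit spaces appear in [7].
* There are orthonormal shearlet bases whose generators have discontinuous Fourier transforms [12]. These generators are not integrable.
* Gabor shearlets have redundancy arbitrarily close to one [3], and certain compactly supported shearlet frames are finitely linearly independent [18].
* Houska [14] excluded shearlet scaling functions with certain regularity properties. This concerns one method of constructing bases.
* Balian–Low theorems exclude smooth Riesz bases in a single orbit of a nilpotent group [10, 8]. They do not apply to curvelets or shearlets.

### Definitions

Put $n=d-1$ and write $z=(z_1,z')\in\mathbb R\times\mathbb R^n$. Let $A=\operatorname{diag}(4,2,\dots,2)$ and $S_yz=(z_1+y\cdot z',z')$. We treat two geometries together.

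**(C) Curvelets.** Let $Y=S^n$, $M=\mathbb R^d\times(Y/\pm)$ and $N(\xi)=(1+|\xi|^2)^{1/2}$. The levels are the integers $j\ge0$. The matrix $B_{j,y}$ multiplies $y$ by $4^j$ and $y^\perp$ by $2^j$.

**(S) Shearlets.** Let $Y=\mathbb R^n$, $M=\mathbb R^d\times Y$ and $N(\xi)=|\xi_1|$. The levels are all $j\in\mathbb Z$, and $B_{j,y}=A^jS_y$. The point $y$ represents the direction $\pm(1,y)$.

The *profile* of a function $m$ at level $j$ and position $p=(x,y)\in M$ is the function $a$ defined by
$$m(z)=2^{j(d+1)/2}a\big(B_{j,y}(z-x)\big).$$
Throughout, we write
$$\zeta=B_{j,y}^{-T}\xi,\qquad H=H_{j,y}(\xi)=\frac{1+|\zeta|}{\min(1,4^{-j}N(\xi))}.$$

A family of functions, each with a level and a position, consists of **molecules of order $K$** if the profiles satisfy
$$|\partial^\alpha\hat a(\zeta)|\le C H^{-K}\qquad(|\alpha|\le K)$$
with a common constant $C$. In (C) these are the parabolic molecules of Grohs and Kutyniok [11], written in dimension $d$. They include the usual curvelets and cone-adapted shearlets, also compactly supported ones with enough smoothness and vanishing moments.

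The family consists of **packets** if its profiles form a bounded subset of $\mathcal S(\mathbb R^d)$ and
$$\operatorname{supp}\hat m\subset\{C^{-1}4^j\le N\le C4^j\}.$$
Packets are molecules of every order.

### Results

**Theorem 1.** *Let $d\ge3$ be odd.*

*(a) $L^2(\mathbb R^d)$ has an orthonormal basis of packets in geometry (C).*

*(b) There are finitely many $\psi_1,\dots,\psi_L\in\mathcal S(\mathbb R^d)$, with $\hat\psi_l$ supported in a set $\{C^{-1}\le|\xi_1|\le C\}$, such that*
$$2^{j(d+1)/2}\,\psi_l(S_kA^jz-m),\qquad j\in\mathbb Z,\ k\in\mathbb Z^{d-1},\ m\in\mathbb Z^d,\ 1\le l\le L,$$
*is an orthonormal basis of $L^2(\mathbb R^d)$.*

*If $d\equiv1\pmod 4$, both bases can be chosen real-valued.*

**Theorem 2.** *Let $d\ge2$ and $K=70d+75$. The following hold in both geometries.*

*(a) If $d$ is even, no family of molecules of order $K$ is a Riesz basis of $L^2(\mathbb R^d)$.*

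*(b) If $d\equiv3\pmod4$, no family of real-valued molecules of order $K$ is a Riesz basis.*

Theorem 2 assumes nothing about the levels, the positions or the dual basis. Neither $K$ nor $L$ is optimized. The consequence for coorbit spaces is Theorem 11.

The obstruction is that a basis of molecules would diagonalize, modulo compact operators, an elliptic operator of nonzero index. Index obstructions of this kind are known for Wannier functions [17]. The construction realizes $L^2(\mathbb R^d)$ as the kernel of a Dirac operator built from Witten's deformation [21]. The kernel lies in form degrees $0$ and $d-1$, which have the same parity exactly when $d$ is odd. We combine this with smooth rotations between adjacent scales, in the spirit of Meyer's wavelets and the Eilenberg swindle.

## 2. Calculus of packets

Define a function on $Y$ by
$$f_\xi(y)=y\cdot\xi\ \text{ in (C)},\qquad f_\xi(y)=\tfrac12\xi_1|y|^2-\xi'\cdot y\ \text{ in (S)}.$$
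Let $\rho$ be the Carnot–Carathéodory metric on $M$ with cometric $(\xi,\eta)\mapsto|\eta|^2+|\nabla f_\xi(y)|^2$. It is the usual contact metric in (C) (see [13, §2]) and the Heisenberg metric in (S). For $p=(x,y)$ and $\tilde p=(\tilde x,\tilde y)$,
$$\rho(p,\tilde p)^2\asymp|y-\tilde y|^2+\begin{cases}|x-\tilde x|^2+|y\cdot(x-\tilde x)|&\text{(C)},\\ |x'-\tilde x'|^2+|(1,y)\cdot(x-\tilde x)|&\text{(S)}.\end{cases}\tag{1}$$
In (C), $|y-\tilde y|$ is taken modulo sign. Closed balls are compact. A ball of radius $r$ has measure $\lesssim r^{2d}$, and the reverse bound also holds, for $r\le1$ in (C) and for all $r$ in (S).

Put $R=1+2^j\rho(p,\tilde p)$, $r_1=1+2^j|y-\tilde y|$ and $r_2=1+|B_{j,y}(x-\tilde x)|$. From (1) and the definitions,
$$R\lesssim r_1+r_2\lesssim R^2,\qquad\|B_{j,y}B_{j,\tilde y}^{-1}\|\lesssim r_1,\qquad r_1\lesssim H_{j,y}(\xi)+H_{j,\tilde y}(\xi).\tag{2}$$
For the last inequality, note that $|\nabla f_\xi(y)|\le2^j|\zeta|$. The sum $|\nabla f_\xi(y)|+|\nabla f_\xi(\tilde y)|$ dominates $|\xi||y-\tilde y|$ in (C) and $|\xi_1||y-\tilde y|$ in (S).

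The function $t(\zeta)=4^{-j}N(\xi)$ satisfies
$$t\le1+|\zeta|,\qquad|\partial_\zeta^\alpha t|\lesssim t^{1-|\alpha|}.\tag{3}$$
Hence Fourier multipliers $h(4^{-j}N)$ with $h\in C^\infty(0,\infty)$ preserve packets of level $j$.

**Lemma 3.** *(a) A packet at $(j,\tilde p)$ is a packet at $(j,p)$, with each Schwartz seminorm of the profile bounded by a power of $R$. Bounded changes of level also preserve packets.*

*(b) Molecules of order $K>d+1$ at $(j,p)$ and $(j,\tilde p)$ satisfy $|\langle m,\tilde m\rangle|\lesssim R^{-(K-d-1)/3}$.*

*Proof.* (a) By (2), the two profiles differ by an affine substitution which, together with its inverse, has coefficients $O(R^2)$. A bounded change of level is a bounded invertible substitution.

(b) Put $\kappa=K-d-1$. Plancherel's theorem and the last inequality in (2) give the bound $r_1^{-\kappa}$. The profiles are $O((1+|z|)^{-K})$, and
$$r_2\lesssim r_1(1+|B_{j,y}(z-x)|)(1+|B_{j,\tilde y}(z-\tilde x)|).$$
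This gives the second bound $(r_1/r_2)^\kappa$. Therefore $|\langle m,\tilde m\rangle|^3\lesssim(r_1r_2)^{-\kappa}$. ∎

An *array* is an index set $I=\bigsqcup_jI_j$ with positions $p_i\in M$ such that each ball of radius $2^{-j}$ contains $p_i$ for only boundedly many $i\in I_j$. By the volume bounds,
$$\sum_{i\in I_j}(1+2^j\rho(p,p_i))^{-2d-1}\lesssim1.$$

A matrix between level-$j$ parts of arrays is **local** if its entries are $O_q(R^{-q})$ for every $q$. An operator $\ell^2(I_j)\to L^2$ is **local** if its $i$-th column is a packet at $(j,p_i)$. An operator into a direct sum is local if its components are. These notions always refer to sequences indexed by $j$, with bounds uniform in $j$. Bounded shifts of level do not affect them.

**Lemma 4.** *(a) Local operators are bounded. If $\Phi,\Phi'$ are local and $X$ is a local matrix, then $\Phi X$ and $\Phi^*\Phi'$ are local.*

*(b) Let $X$ be a local square matrix with $\|X^k\|\le Cr^k$ for all $k$, where $r>0$. If $g$ is holomorphic on a disc about $0$ of radius greater than $r$, then $g(X)$ is local.*

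*(c) If $h\in C_c^\infty(0,\infty)$, then $h(4^{-j}N)=\Phi\Phi'^*$ with $\Phi,\Phi'$ local.*

*Proof.* (a) Use Lemma 3 and Schur's test.

(b) We use a commutator argument in the manner of Jaffard [15]. Fix $i_0$ and let $\Lambda$ be multiplication by $\Lambda_i=\min(2^j\rho(p_i,p_{i_0}),T)$. By Schur's test, each iterated commutator $\operatorname{ad}_\Lambda^qX$ is bounded uniformly in $j,i_0,T$. Leibniz's rule gives $\|\operatorname{ad}_\Lambda^q(X^k)\|\lesssim_qk^qr^k$. The $(i,i_0)$ entry of this operator is $\Lambda_i^q(X^k)_{ii_0}$. Let $T\to\infty$ and sum the power series.

(c) This is the usual frame construction. Take a $2^{-j}$-net of directions $y$, and a real $g\in C_c^\infty(\mathbb R^d)$ equal to $1$ on a large ball. Put $g_y(\xi)=g(B_{j,y}^{-T}\xi)$. Choose a real $\chi\in C_c^\infty(0,\infty)$ with $\chi h=h$.

On the support of $\chi(4^{-j}N)$ we have $\sum g_y^2\ge1$, and by (2) only neighbouring $g_y$ overlap. Expand $\hat f\,\chi(4^{-j}N)\,g_y(\sum g_{\tilde y}^2)^{-1/2}$ in a Fourier series on a fixed cube in the variable $\zeta$. Multiply by $h(4^{-j}N)\,g_y(\sum g_{\tilde y}^2)^{-1/2}$ and sum over $y$. This is the required factorization. ∎

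## 3. Proof of Theorem 2

Put $K_1=7d+7$ and $K_2=2K_1+1$, so that $K=5K_2$.

**Lemma 5.** *Let $(g_i)$ be molecules of order $K_2$ indexed by an array, with $\|g_i\|_2\to0$. Then the synthesis operator $c\mapsto\sum c_ig_i$ is compact from $\ell^2$ to $L^2$.*

*Proof.* Choose $0\le\chi\in C_c^\infty(\frac14,4)$ with $\sum_{k\in\mathbb Z}\chi(4^{-k}t)=1$. Put $g_i^k=\chi(4^{-j_i-k}N)g_i$. On the spectrum of $g_i^k$ we have $H\gtrsim4^{|k|}$. By (3), the functions $4^{|k|}g_i^k$ are molecules of order $K_1$, uniformly in $k$.

Let $\eta=\sup\|g_i\|_2$. For $i,i'$ of the same level, Lemma 3 gives
$$|\langle g_i^k,g_{i'}^k\rangle|\lesssim\min(\eta^2,16^{-|k|}R^{-2d-2})\le\eta^{1/(d+1)}4^{-|k|}R^{-2d-1}.$$
For fixed $k$, levels differing by at least $2$ are orthogonal. Schur's test and summation over $k$ bound the synthesis operator by $C\eta^{1/(2d+2)}$. Apply this to cofinite subfamilies. ∎

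Suppose that $(m_i)_{i\in I}$ is a Riesz basis of molecules of order $K$, with invertible synthesis operator $\Psi$. Then $I$ is an array. Indeed, the molecules of level $j$ within distance $2^{-j}$ of $p$ have profiles at $(j,p)$ in a fixed compact subset of $L^2$, while the vectors of a Riesz basis are uniformly separated in norm.

We use two classical facts [19, 2, 1]. Let $\mathfrak P$ be the $C^*$-algebra generated by the compact operators and the operators $b(x)\sigma(-i\nabla)$. Here $b\in C_0(\mathbb R^d)$, and $\sigma$ is smooth and homogeneous of degree $0$ for large $|\xi|$.

* **Symbols.** The principal symbol identifies $\mathfrak P$ modulo compacts with $C_0(\mathbb R^d\times S^{d-1})$.
* **Index.** Let $v:\mathbb R^d\times S^{d-1}\to GL(r,\mathbb C)$ be smooth and equal to $1$ off a compact set. An operator in $1+M_r(\mathfrak P)$ with symbol $v$ is Fredholm, of index $c_d\int\operatorname{tr}(v^{-1}dv)^{2d-1}$. The constant is such that this expression equals $\pm1$ for Bott's generator
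$$S^{2d-1}\subset\mathbb C^d\ni w\longmapsto\mathfrak c(w)=w\wedge+\,\iota_{\bar w}:\ \Lambda^{\rm even}\mathbb C^d\to\Lambda^{\rm odd}\mathbb C^d.$$

Let $O\subset M$ be the set of positions whose direction lies in the cone $|\xi'|<|\xi_1|$. Then $O\cong\mathbb R^{2d-1}$. It lifts to two disjoint antipodal sheets $O_\pm\subset\mathbb R^d\times S^{d-1}$. For $a\in C_0(O)$, extended by zero, let $\Delta_a$ be the diagonal matrix with entries $a_i=a(p_i)$ if $j_i\ge0$, and $a_i=0$ otherwise.

**Proposition 6.** *If $T\in\mathfrak P$ has symbol $a$ on both sheets and $0$ elsewhere, then $T\Psi-\Psi\Delta_a$ is compact.*

*Proof.* By density and the symbol isomorphism, we may take $a=b(x)\sigma_0(y)$ with $\hat b\in C_c^\infty$ and $\sigma_0\in C_c^\infty$, and $T=b\,\sigma(-i\nabla)$. Here $\sigma$ is supported in the cone and agrees for large $|\xi|$ with the even homogeneous extension of $\sigma_0$. We may assume that $|\xi_1|\ge1+2|\theta|$ whenever $\xi\in\operatorname{supp}\sigma$ and $\theta\in\operatorname{supp}\hat b$. We apply Lemma 5 to $g_i=Tm_i-a_im_i$.

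*The $g_i$ are molecules of order $K_2$.* On $\operatorname{supp}\sigma$ we have
$$\|B_{j,y}\|/N(\xi)+\|B_{j,y}^{-1}\|\lesssim H^2.$$
This is immediate in (C). In (S) it follows from
$$4^{-j}\le|\zeta_1|\le H,\qquad|y|\le1+|\zeta'||\zeta_1|^{-1/2}\lesssim H.\tag{4}$$
Thus $|\partial_\zeta^\alpha\sigma|\lesssim H^{2|\alpha|}$. Also $H(\xi+\theta)\lesssim H(\xi)^3$ for $\theta\in\operatorname{supp}\hat b$, since $N(\xi+\theta)\asymp N(\xi)$.

After multiplication by $\sigma$, the derivatives of order at most $K_2$ of the Fourier transform of a profile are $O(H^{-3K_2})$. After the convolution with $\hat b$ they are $O(H^{-K_2})$.

*We have $\|g_i\|_2\to0$.* Since $I$ is an array, every sequence of distinct indices has a subsequence of one of three types.

1. $j_i\to+\infty$. Up to a uniformly small error, $\hat m_i$ lives where $H$ is bounded. There $|\xi|\to\infty$, and the direction of $\xi$ is within $O(2^{-j_i})$ of $y_i$. Hence $(\sigma(-i\nabla)-\sigma_0(y_i))m_i\to0$. For $y_i\in\operatorname{supp}\sigma_0$ we have $\|B_{j_i,y_i}^{-1}\|\to0$, so $(b-b(x_i))m_i\to0$.
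2. We are in (S), and $j_i\to-\infty$ or $|y_i|\to\infty$. Then $a_i=0$ eventually, and $\sigma(-i\nabla)m_i\to0$ by (4).
3. $j_i$ and $y_i$ are bounded and $|x_i|\to\infty$. Then $a_i\to0$ and $Tm_i\to0$, because $b$ vanishes at infinity. ∎

The proposition applies entrywise to matrix symbols.

**Proof of (a).** Compose Bott's generator with a smooth map $O\to S^{2d-1}$ of degree one that is constant off a compact set. Multiply by a constant matrix to get $v:O\to GL(r,\mathbb C)$ equal to $1$ off a compact set. Let $T$ have symbol $v$ on both sheets and $1$ elsewhere.

The antipodal map of $S^{d-1}$ has degree $(-1)^d$. Hence
$$\operatorname{ind}T=\pm(1+(-1)^d)=\pm2.$$
By Proposition 6, $\Psi^{-1}T\Psi$ is a compact perturbation of the invertible block-diagonal operator $1+\Delta_{v-1}$. So its index is $0$, a contradiction.

**Proof of (b).** Transposes refer to the bilinear forms $\int f\cdot g$ and $\sum c_ic_i'$.

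For Fredholm operators with $T^T=-T$, the parity of $\dim\ker T$ is locally constant. Indeed, by taking a Schur complement, the kernel of a nearby skew operator is identified with the kernel of a skew matrix of size $\dim\ker T$, and such a matrix has even rank. So this parity is invariant under compact skew perturbations.

Let $u\mapsto u^t$ be reversal in $\Lambda\mathbb C^d$, and let $\beta(u,u')$ be the top coefficient of $u^t\wedge u'$. Then
$$\beta(\mathfrak c(w)u,u')=\beta(u,\mathfrak c(w)u'),\qquad\beta(u',u)=(-1)^{d(d-1)/2}\beta(u,u').$$
For $d\equiv3\pmod4$, the form $\beta(\mathfrak c(w)\,\cdot,\cdot)$ on $\Lambda^{\rm even}$ is therefore skew and nondegenerate. So Bott's generator can be written with skew matrices. As in (a), we obtain an invertible skew matrix function $a$ on $O$, equal to a constant $a_\infty$ off a compact set.

Let $T_+$ have symbol $aa_\infty^{-1}$ on $O_+$ and $1$ elsewhere. After composing $a$ with a reflection of $O$ if necessary, $\operatorname{ind}T_+=-1$. After a finite-rank change, $T_+$ is injective. Then
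$$T=T_+a_\infty T_+^T$$
is skew and has a one-dimensional kernel. Transposition sends a symbol $v(x,\omega)$ to $v(x,-\omega)^T$. Hence $T$ has symbol $a$ on both sheets and $a_\infty$ elsewhere.

Put $\Delta=a_\infty+\Delta_{a-a_\infty}$, which is invertible and skew. Proposition 6, applied to $T$ and $T^*$, shows that $\Psi^*\Psi$ commutes with $\Delta$ modulo compacts. If the $m_i$ are real, then $\Psi_0=\Psi(\Psi^*\Psi)^{-1/2}$ is a real unitary. So $\Psi_0^*T\Psi_0$ is a compact skew perturbation of $\Delta$. The two kernels have dimensions $1$ and $0$, a contradiction. ∎

## 4. A Dirac operator with kernel $L^2(\mathbb R^d)$

From now on $d\ge3$ is odd, so $n$ is even. Write $\mathcal H=L^2(\mathbb R^d)$.

On complex differential forms on $Y$, put $\hat c(v)=v\wedge+\,\iota_v$ and consider Witten's operator
$$D_\xi=d_Y+d_Y^*+\hat c(\nabla f_\xi).$$
It exchanges even and odd forms. The Hessian of $f_\xi$ is $O(N(\xi))$, so the Weitzenböck formula gives
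$$\|\nabla u\|^2+\big\||\nabla f_\xi|u\big\|^2\le\|D_\xi u\|^2+CN(\xi)\|u\|^2.\tag{5}$$

**Case (S).** On $q$-forms, $D_\xi^2=-\Delta_y+|\xi_1y-\xi'|^2+\xi_1(2q-n)$. For $\xi_1\ne0$ its spectrum lies in $2|\xi_1|\mathbb N_0$. Its kernel is spanned by the unit vector
$$w_\xi=(|\xi_1|/\pi)^{n/4}e^{-|\xi_1y-\xi'|^2/(2|\xi_1|)}\cdot\begin{cases}1,&\xi_1>0,\\ \mathrm{vol},&\xi_1<0.\end{cases}$$

**Case (C).** By Hodge theory for the complex $e^{-f_\xi}d_Ye^{f_\xi}$, the kernel is two-dimensional. It is spanned by $e^{-f_\xi}$ and $e^{f_\xi}\mathrm{vol}$.

We use Witten's spectral gap [21; 6, Ch. 11]: for a Morse function $f$ with $k$ critical points on a closed manifold, the $(k+1)$-st eigenvalue of the Witten Laplacian of $tf$ is at least $ct$ for large $t$. Here $k=2$. By rotation invariance and continuity in $\xi$, the nonzero eigenvalues of $D_\xi^2$ are $\gtrsim N(\xi)$ for all $\xi$.

We now pass to $Y/\pm$. Let $\nu=\hat c(e_1)\cdots\hat c(e_n)$, for an oriented orthonormal frame. Since $n$ is even, $\nu$ preserves parity, $\nu D_\xi=D_{-\xi}\nu$, and $\nu^2=(-1)^{n/2}$. The antipodal pullback $\alpha$ satisfies $\alpha D_\xi=D_{-\xi}\alpha$. It anticommutes with $\nu$, because the antipodal map reverses orientation.

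Put $\tau=\kappa\alpha\nu$, with $\kappa=1$ if $n\equiv2$ and $\kappa=i$ if $n\equiv0\pmod4$. Then $\tau$ is a unitary involution that preserves parity and commutes with $D_\xi$. We restrict to $\tau$-invariant forms. These are the sections of a graded Hermitian bundle of rank $2^n$ over $Y/\pm$. The kernel is now spanned by the unit vector
$$w_\xi=e^{i\pi/4}\Big(2\int_Ye^{2f_\xi}\Big)^{-1/2}\big(e^{-f_\xi}-\kappa e^{f_\xi}\mathrm{vol}\big).$$

**Both cases.** Let $G=G^+\oplus G^-$ be the space of $L^2$ sections over $M$, split by parity. Using the Fourier transform in $x$, define a self-adjoint operator $D$ on $G$ and an isometry $W:\mathcal H\to G$ by
$$\widehat{Du}(\xi)=D_\xi\hat u(\xi),\qquad\widehat{Wf}(\xi)=\hat f(\xi)w_\xi.$$
Then
$$\operatorname{ran}W=\ker D\subset G^+,\qquad D^2\ge cN\ \text{ on }(\ker D)^\perp.\tag{6}$$
Let $V=\operatorname{sign}(D)|_{G^+}$, with $\operatorname{sign}0=0$. By (6),
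$$(W^*,V):G^+\longrightarrow\mathcal H\oplus G^-\quad\text{is unitary.}\tag{7}$$
Define the *energy* by $\mathcal E=D^4+N^2$ on $G$ and $\mathcal E=N^2$ on $\mathcal H$. Both $V$ and $W$ intertwine the energies.

Since $f_\xi$ is linear in $\xi$, $D$ is a first-order differential operator on $M$. The square of its principal symbol is the cometric of the complete metric $\rho$. By finite propagation speed [5], $e^{itD}$ enlarges supports by at most $|t|$ in this metric.

### Discretization

Fix a large integer $k_0$, to be chosen in Section 5, and put $\varepsilon=2^{-k_0}$. At level $j$, partition $M$ into *cells*, each lying between two concentric balls of radii comparable to $2^{-j-k_0}$.

In (C), take the Voronoi cells of a maximal $2^{-j-k_0}$-separated set.

In (S), let $\Gamma$ be the group of maps
$$(x,y)\mapsto(S_k^{-1}(x+m),\,y+k),\qquad k\in\mathbb Z^n,\ m\in\mathbb Z^d.$$
Put $\delta(x,y)=(A^{-1}x,y/2)$ and $\Gamma_j=\delta^j\Gamma\delta^{-j}$. Each $\Gamma_j$ acts freely and isometrically, and has index $4^d$ in $\Gamma_{j+1}$. Take as cells the sets $\delta^{j+k_0}\gamma[-\frac12,\frac12)^{2d-1}$, $\gamma\in\Gamma$.

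These maps act unitarily on $\mathcal H$, by $f\mapsto f(S_k\cdot-m)$ and $f\mapsto2^{(d+1)/2}f(A\,\cdot)$. They also act unitarily on $G$, coefficient by coefficient. The formulas above show that $W$ intertwines the two actions, that $\Gamma_j$ commutes with $D$ and $N$, and that $\delta^{-1}D\delta=2D$ and $\delta^{-1}N\delta=4N$.

On each cell choose an orthonormal frame of the bundle that respects parity and depends only on $y$. Use one constant frame in (S), and restrictions of finitely many smooth local frames in (C). Multiply the frame vectors by the normalized indicator of the cell. This gives an orthonormal system in $G$, indexed by a set $I_j$.

Denote its closed span by $F_j=F_j^+\oplus F_j^-\cong\ell^2(I_j)$, and the projection onto it by $E_j$. Give the $2^n$ indices of each cell positions in that cell, so that all positions of level $j$ are $c\,2^{-j-k_0}$-separated. In (S) do this equivariantly under $\Gamma_j$ and $\delta$. Then $I=\bigsqcup I_j$ is an array.

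Locality constants may depend on $k_0$. Constants in $O(\varepsilon)$ do not.

**Lemma 7.** *If $u\in G$ has energy at most $3\cdot16^j$, then $\|u-E_ju\|=O(\varepsilon)\|u\|$.*

*Proof.* Put $k=j+k_0$. A cell with centre $(x_0,y_0)$ lies in a box
$$|y-y_0|\le C2^{-k},\qquad|B_{k,y_0}(x-x_0)|\le C.$$
These boxes have bounded overlap. Apply the Euclidean Poincaré inequality on each rescaled box, and use (2) to replace $y_0$ by $y$. This gives
$$\|u-E_ju\|^2\lesssim4^{-k}\|\nabla_yu\|^2+\|B_{k,y}^{-T}\nabla_xu\|^2+4^{-k}\langle Nu,u\rangle.$$
The last term accounts for the derivatives of the frames in (C), where $N\ge1$. Now $|B_{k,y}^{-T}\xi|\le2^{-k}|\nabla f_\xi(y)|+4^{-k}N(\xi)$. By Plancherel's theorem and (5), the right side is
$$\lesssim4^{-k}\big(\|Du\|^2+\langle Nu,u\rangle\big)+16^{-k}\|Nu\|^2\lesssim\varepsilon^2\|u\|^2.\qquad∎$$

**Lemma 8.** *Let $g\in C^\infty(\mathbb R)$ vanish for large positive arguments, and put $g_j=g(16^{-j}\mathcal E)$. Let $j',j''\in\{j,j+1\}$.*

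*(a) The matrix of $E_{j'}g_j|_{F_{j''}}$ is local.*

*(b) If $g$ also vanishes near $0$, then $E_{j'}g_j\operatorname{sign}(D)|_{F_{j''}}$ and $g_jW^*|_{F_{j''}}$ are local.*

*Proof.* In the situation of (b), (6) shows that on the support of $g_j$ the nonzero spectral values of $2^{-j}D$ are bounded away from $0$. So there we may replace $\operatorname{sign}(D)$ by a fixed smooth odd function of $2^{-j}D$.

Thus $g_j$ in (a), and $g_j\operatorname{sign}(D)$ in (b), have the form $h_j(2^{-j}D,4^{-j}\xi)$ with $h_j$ bounded in $C_c^\infty$. In (S), only the variable $\xi_1$ occurs. By Fourier inversion, this operator is an integral, against a rapidly decreasing function of $(t,v)$, of $e^{it2^{-j}D}$ composed with translation in $x$ by $4^{-j}v$. In (S), $v$ is parallel to the first axis. By finite propagation and (1), the integrand moves supports by $O(2^{-j}(1+|t|+|v|))$. This proves both claims about matrices.

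On $\mathcal H$ we have $g_j=h(4^{-j}N)$ with $h\in C_c^\infty(0,\infty)$. A basis vector of $F_{j''}$ is supported in one cell and has $L^1$ norm $O(2^{-jd})$. By the formula for $W^*$ and Lemma 3(a), it suffices to show that the components of
$$\zeta\longmapsto2^{-jn/2}\,h(4^{-j}N(\xi))\,w_\xi(y),\qquad\xi=B_{j,y}^T\zeta,$$
are bounded in $\mathcal S$, uniformly in $j$ and $y$.

In (S) they equal $h(|\zeta_1|)(|\zeta_1|/\pi)^{n/4}e^{-|\zeta'|^2/(2|\zeta_1|)}$ on one half-space and $0$ on the other.

In (C) the claim is clear for bounded $j$, since $w_\xi$ is smooth in $\xi$. For large $j$, rotate $y$ to the first axis. Up to constants, the components of $w_\xi(y)$ are $\mathcal I(|\xi|)^{-1/2}e^{-q_\pm}$, where
$$q_\pm=|\xi|\mp\xi_1,\qquad\mathcal I(t)=\int_0^2e^{-2tu}(u(2-u))^{n/2-1}du.$$
For $t\ge1$ we have $\mathcal I(t)\asymp t^{-n/2}$ and $|\mathcal I^{(k)}(t)|\lesssim t^{-n/2-k}$. Hence $2^{-jn/2}\mathcal I(|\xi|)^{-1/2}$ has bounded $\zeta$-derivatives on the support of $h(4^{-j}N)$.

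On this support, $r=(\zeta_1^2+4^{-j}|\zeta'|^2)^{1/2}\asymp1$ and $q_\pm=4^j(r\mp\zeta_1)$. Where $\pm\zeta_1\ge0$, we have $q_\pm=|\zeta'|^2/(r\pm\zeta_1)$. Elsewhere $q_\pm\asymp4^j$. In both regions $q_\pm\gtrsim|\zeta'|^2$ and $|\partial^\alpha q_\pm|\lesssim1+q_\pm$. The claim follows. ∎

## 5. Proof of Theorem 1

Let $F=\bigoplus_jF_j=\ell^2(I)$ be the external direct sum. We first construct a localized unitary $F\to\mathcal H\oplus F$. We then absorb the extra summand into $\mathcal H$.

**Proposition 9.** *If $k_0$ is large, there is a unitary $U:F\to\mathcal H\oplus F$ whose restriction to $F_j$ is a local operator into $\mathcal H\oplus F_{j-1}\oplus F_j\oplus F_{j+1}$. In (S), $U$ commutes with $\delta$, and $U|_{F_j}$ commutes with $\Gamma_{j-1}$.*

In (C) we set $F_{-1}=0$.

*Proof.* **Step 1: exact formulas on $G$.** Choose a smooth nonincreasing function $\theta$ equal to $\pi/2$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Let $s_j,c_j$ be the sine and cosine of $\theta(16^{1-j}\mathcal E)$. Let $s_j',c_j'$ be the sine and cosine of $\theta(16^{1-j}\mathcal E/2)$.

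By (7), the map
$$G^+\ni u\longmapsto(s_jW^*u,\ c_ju+s_jVu)\in\mathcal H\oplus G$$
is an isometry. On $\mathcal H\oplus G^+\oplus G^-$, its range projection is
$$e_j=\begin{pmatrix}s_j^2&c_js_jW^*&0\\ c_js_jW&1-s_j^2&c_js_jV^*\\ 0&c_js_jV&s_j^2\end{pmatrix}.\tag{8}$$
Define $J_j:G^+\oplus G^-\to G\oplus\mathcal H\oplus G$ by
$$J_j(u,v)=\big(-s_ju+c_js_j'Vu+c_j'v,\quad c_js_{j+1}W^*u,\quad c_{j+1}u+c_j's_{j+1}Vu-s_j'v\big).$$
Let $e_j$ act on $\mathcal H$ and the first copy of $G$, and let $e_{j+1}$ act on $\mathcal H$ and the last copy. Write $1_{\rm first}$ for the projection onto the first copy. We claim that
$$J_j^*J_j=1,\qquad J_jJ_j^*=e_{j+1}+1_{\rm first}-e_j.\tag{9}$$
All these operators intertwine the energy, so we can check (9) on three energy ranges, using (7).

* If $\mathcal E\le4\cdot16^{j-1}$, then $J_j(u,v)=(-s_ju+c_jVu,\ c_jW^*u,\ -v)$. The $u$-part is an isometry onto the complement of $\operatorname{ran}e_j$ in $G\oplus\mathcal H$. Also $e_{j+1}$ projects onto $\mathcal H\oplus G^-$.
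* If $4\cdot16^{j-1}<\mathcal E\le16^j$, then $J_j(u,v)=(s_j'Vu+c_j'v,\ W^*u,\ c_j'Vu-s_j'v)$. This is unitary onto $G^-\oplus\mathcal H\oplus G^-$. Here $e_j$ projects onto $G^+$, and $e_{j+1}$ onto $\mathcal H\oplus G^-$.
* If $\mathcal E>16^j$, then $J_j(u,v)=(v,\ s_{j+1}W^*u,\ c_{j+1}u+s_{j+1}Vu)$. This is unitary onto $G^-\oplus\operatorname{ran}e_{j+1}$, and $e_j$ projects onto $G^+$.

This proves (9).

**Step 2: discrete projections.** Let $\tilde e_j$ be the compression of $e_j$ to $\mathcal H\oplus F_j$. By (8) and Lemma 7, $\|[e_j,1\oplus E_j]\|=O(\varepsilon)$. So $z_j=\tilde e_j-\tilde e_j^2$ is $O(\varepsilon)$, and we may assume $\|z_j\|\le1/8$.

Let $\pi_j$ be the spectral projection of $\tilde e_j$ for $(\frac12,\infty)$. Since $(2\tilde e_j-1)^2=1-4z_j$,
$$\pi_j=\tilde e_j+(2\tilde e_j-1)\,z_j\,g(z_j),\qquad g(t)=\frac{(1-4t)^{-1/2}-1}{2t}.\tag{10}$$
In particular $\pi_j=\tilde e_j+O(\varepsilon)$.

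We claim that $\pi_j\Phi$ is local whenever $\Phi$ is. By (8) and Lemma 8,
$$\tilde e_j=\begin{pmatrix}s_j^2&P\\ P^*&X\end{pmatrix}$$
with $P$ and $X$ local. So the claim holds for $\tilde e_j$. The blocks of $z_j$ are
$$s_j^2c_j^2-PP^*,\qquad c_j^2P-PX,\qquad(c_j^2P-PX)^*,\qquad X-X^2-P^*P.$$
Apply Lemma 4(c) to $s_j^2c_j^2$ and take a disjoint union of index sets. This gives $z_j=\Phi_1\Phi_2^*$ with $\Phi_1,\Phi_2$ local.

The local matrix $\Phi_2^*\Phi_1$ has $k$-th power $\Phi_2^*z_j^{k-1}\Phi_1$, of norm $\lesssim8^{-k}$. The function $g$ is holomorphic for $|t|<\frac14$, and
$$z_jg(z_j)=\Phi_1\,g(\Phi_2^*\Phi_1)\,\Phi_2^*.$$
The claim now follows from Lemma 4 and (10).

By (8), $\tilde e_j$ is the identity on the subspace $\{N^2\le2\cdot16^{j-1}\}$ of $\mathcal H$, and is zero on $\{N^2\ge3\cdot16^{j-1}\}$. The same is therefore true of $\pi_j$.

On $\mathcal H\oplus F$, let $Q_j$ equal $\pi_j$ on $\mathcal H\oplus F_j$, the identity on $F_k$ for $k<j$, and zero on $F_k$ for $k>j$. By the previous paragraph, $Q_j\le Q_{j+1}$ and $Q_j\to1$ strongly as $j\to\infty$. In (S), $Q_j\to0$ strongly as $j\to-\infty$. In (C) we have $\mathcal E\ge1$, so $s_0=0$ and $Q_0$ projects onto $F_0^+$.

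Thus the projections
$$Z_j=Q_{j+1}-Q_j=\pi_{j+1}+1_{F_j}-\pi_j,$$
together with $1_{F_0^+}$ in (C), form an orthogonal decomposition of $\mathcal H\oplus F$.

**Step 3: a basis for $\operatorname{ran}Z_j$.** Put $\Pi=E_j\oplus1\oplus E_{j+1}$, and let $\Pi'$ project $G^+\oplus G^-$ onto $F_{j+1}^+\oplus F_j^-$. Above energy $3\cdot16^j$, $J_j$ equals the map $(u,v)\mapsto(v,0,u)$. That map intertwines $\Pi'$ and $\Pi$. Lemma 7 therefore gives
$$\Pi J_j-J_j\Pi'=O(\varepsilon).$$

Let $\tilde J_j$ be the restriction of $\Pi J_j$ to $F_{j+1}^+\oplus F_j^-$. It is local by Lemma 8, because the coefficients of $V$ and $W^*$ in $J_j$ vanish at both low and high energy. By (9),
$$\tilde J_j^*\tilde J_j=1+O(\varepsilon),\qquad\tilde J_j\tilde J_j^*=Z_j+O(\varepsilon).$$
By Step 2, $T_j=Z_j\tilde J_j$ is local. It satisfies $T_j^*T_j=1+O(\varepsilon)$ and $T_jT_j^*=Z_j+O(\varepsilon)$.

Fix $k_0$ so large that both errors are below $1/2$. Then
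$$U_j=T_j(T_j^*T_j)^{-1/2}$$
is unitary from $F_{j+1}^+\oplus F_j^-$ onto $\operatorname{ran}Z_j$, and it is local by Lemma 4. Let $U$ be the direct sum of the $U_j$, together with the identity on $F_0^+$ in (C).

In (S), every operator used to define $U_j$ commutes with $\Gamma_j$, and conjugation by $\delta$ raises its index by one. This gives the stated symmetries. ∎

**Lemma 10.** *There are an integer $r\ge1$, a subset $I'\subset I$ and maps as follows.*

*(a) A bijection $\beta$ from the disjoint union of $I'$ and $r$ copies of $I$ onto $I'$. It changes levels by $O(1)$, and moves positions of level $j$ by $O(2^{-j})$.*

*(b) An isometry $\Theta:\ell^2(I')\to\mathcal H$ that is local on each level.*

*In (S), both maps commute with $\delta$, and on level $j$ they commute with $\Gamma_j$.*

*Proof.* (a) In (C), for a fixed large $b$, every cell of level $j$ contains two cells of level $j+b$. This gives injections $\iota_0,\iota_1:I\to I$ with disjoint ranges and the required bounds. Take $r=1$ and $I'=\bigcup_{k\ge0}\iota_1^k\iota_0(I)$. Let $\beta$ be $\iota_1$ on $I'$ and $\iota_0$ on the copy of $I$.

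In (S), $\Gamma_0$ acts freely on $I_0$ and $I_1$ with finitely many orbits, and $I_1$ has $4^d$ times as many orbits as $I_0$. Choose an equivariant bijection from $4^d$ copies of $I_0$ onto $I_1$, and transport it to all levels by $\delta$. Take $I'=I$ and $r=4^d-1$.

(b) Fix a real nonzero $\chi\in C_c^\infty(1,2)$. Let $\varphi_{k,p}$ be the unit vector whose Fourier transform is a positive multiple of
$$\chi(4^{-k}N(\xi))\,e^{-|B_{k,y}^{-T}\xi|^2}e^{-ix\cdot\xi},$$
with $k\ge1$ in (C). These are real-valued packets, and different levels have disjoint spectra.

Let $\Phi_j$ have columns $\varphi_{j+b,p_i}$, $i\in I_j'$, where $b$ is a large integer. The positions $p_i$ are separated. So Lemma 3(b) at level $j+b$ and Schur's test give $\|\Phi_j^*\Phi_j-1\|\le C2^{-b}$, with $C$ independent of $j$ and $b$. Fix $b$ with $C2^{-b}<1/2$. On level $j$ put $\Theta=\Phi_j(\Phi_j^*\Phi_j)^{-1/2}$, which is local by Lemma 4. ∎

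**The basis.** Regard $\beta$ as a unitary $\ell^2(I')\oplus F^r\to\ell^2(I')$. Then
$$\Omega(f,u)=(1-\Theta\Theta^*)f+\Theta\beta(\Theta^*f,u)$$
is a unitary $\mathcal H\oplus F^r\to\mathcal H$. Hence
$$\mathcal U=\Omega\circ(U\oplus1_{F^{r-1}}):F^r\longrightarrow\mathcal H$$
is unitary, and its columns are an orthonormal basis of $\mathcal H$.

A packet of level $j$ is orthogonal to all packets whose level is far from $j$. So each column of $\mathcal U$ involves only levels within a fixed distance of its own. By Lemma 4(a), the columns are packets. This proves (a).

In (S), $\mathcal U$ commutes with $\delta$. There is also a fixed $b_1$ such that on level $j$ it commutes with $\Gamma_{j-b_1}$. The group $\Gamma$ acts freely on the indices of level $b_1$, with finitely many orbits. Let $\psi_1,\dots,\psi_L$ be the columns belonging to orbit representatives. The basis is then $\{\delta^j\gamma\psi_l:j\in\mathbb Z,\ \gamma\in\Gamma,\ l\le L\}$, which is the system in (b).

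**Real bases.** Suppose $n\equiv0\pmod4$. Define $\nu$ in (S) by the same formula as in (C). Then $\nu^2=1$, and $\nu$ exchanges $1$ and $\mathrm{vol}$.

The map $\mathcal Cu=\nu\bar u$ is an antiunitary involution that preserves parity. It commutes with $N$. It commutes with $D$, since complex conjugation and $\nu$ each replace $D_\xi$ by $D_{-\xi}$. In (C) it commutes with $\tau=i\alpha\nu$. Our formulas give $\nu\overline{w_{-\xi}}=w_\xi$, so $\mathcal CWf=W\bar f$.

Choose the frames defining $F_j$ to be fixed by $\mathcal C$. Then $\pi_j$, $U_j$, $\Theta$ and $\beta$ all commute with the conjugations. So the columns of $\mathcal U$ are real-valued. This completes the proof of Theorem 1. ∎

## 6. Coorbit spaces

Let $X=[0,\infty)\times M$ in (C) and $X=\mathbb R\times M$ in (S), with measure $d\mu=4^{d\cdot t}\,dt\,dp$. In (S) this is the connected shearlet group with its left Haar measure.

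Let $(\varphi_{t,p})$ be a Parseval continuous frame of packets at $(\lfloor t\rfloor,p)$, such as a band-limited continuous curvelet or shearlet frame. Put $\mathcal Vf(t,p)=\langle f,\varphi_{t,p}\rangle$.

Let $\mathcal Y$ be a rich solid quasi-Banach function space on $X$, in the sense of [16]. Assume that for some $a>0$ the operator
$$\mathcal Ku(t,p)=\int_{|t'-t|\le1}(1+2^t\rho(p,p'))^{-a}|u(t',p')|\,d\mu(t',p')$$
is bounded on $\mathcal Y$.

By Schur's test this holds for mixed Lebesgue spaces with exponents in $[1,\infty]$ and weights $2^{st}$. It also holds whenever the Peetre–Wiener maximal operator, defined by replacing the integral with an essential supremum, is bounded on $\mathcal Y$. Spaces of that type are used in [16] to treat variable exponents and exponents below one.

Let $\mathcal S_C$ be the space of Schwartz functions with spectrum in $\{C^{-1}\le N\le C\}$. As reservoir take the space $\mathcal R$ of antilinear functionals on $\bigcup_C\mathcal S_C$ that are continuous on each $\mathcal S_C$. (See [16, §2.4] on changing the reservoir.) Put
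$$\mathrm{Co}\,\mathcal Y=\{f\in\mathcal R:\mathcal Vf\in\mathcal Y\},\qquad\|f\|=\|\mathcal Vf\|_{\mathcal Y}.$$

Let $(\psi_i)$ be a basis from Theorem 1, and put $X_i=[j_i,j_i+1)\times B_\rho(p_i,2^{-j_i})$. Let $\mathcal Y^\flat$ be the space of sequences $c$ with $u_c=\sum|c_i|1_{X_i}\in\mathcal Y$, with quasi-norm $\|u_c\|_{\mathcal Y}$.

**Theorem 11.** *Let $d$ be odd. For every such $\mathcal Y$, the map $f\mapsto(\langle f,\psi_i\rangle)_i$ is an isomorphism of $\mathrm{Co}\,\mathcal Y$ onto $\mathcal Y^\flat$. If the finite sequences are dense in $\mathcal Y^\flat$, then $(\psi_i)$ is an unconditional basis of $\mathrm{Co}\,\mathcal Y$.*

*Proof.* By Lemma 3, the coefficients of a function in $\mathcal S_C$, with respect to the basis or the continuous frame, occupy finitely many levels and decay rapidly. Both expansions therefore converge in some $\mathcal S_{C'}$.

It follows that $f\mapsto c=(\langle f,\psi_i\rangle)$ is a bijection from $\mathcal R$ onto the sequences that grow at most polynomially on each level. It also follows that
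$$c_i=\int\mathcal Vf(t,p)\langle\varphi_{t,p},\psi_i\rangle\,d\mu,\qquad\mathcal Vf(t,p)=\sum_ic_i\langle\psi_i,\varphi_{t,p}\rangle.$$
Every $c\in\mathcal Y^\flat$ has such growth, because $\mathcal Ku_c$ is finite almost everywhere.

The kernel $\langle\psi_i,\varphi_{t,p}\rangle$ vanishes unless $|t-j_i|\le C$, and it decays rapidly by Lemma 3. The sets $X_i$ have bounded overlap and measure $\asymp1$. Hence, for a fixed integer $b$,
$$u_c\lesssim\mathcal K^b(\mathcal Vf),\qquad|\mathcal Vf|\lesssim\mathcal K^bu_c.$$
Solidity gives the isomorphism. The last assertion follows because $\mathcal Y^\flat$ is solid. ∎
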